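# A Fano variety with irrational alpha invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a klt Fano fourfold whose α-invariant is $42/(13-\sqrt5)$. Hence the α-invariant of a Fano variety need not be rational, and need not be computed by any pluri-anticanonical divisor. This gives a negative answer to Tian's question in the case left open by Birkar. We also give a smooth Fano threefold with $\alpha_k>\alpha$ for every odd $k$. This disproves Tian's stabilization conjecture in its original setting of anticanonically polarized Fano manifolds.

## 1. Introduction

We work over $\mathbb C$. A *log Fano pair* is a projective klt pair $(X,\Delta)$, with $\Delta$ an effective $\mathbb Q$-divisor, such that $-(K_X+\Delta)$ is ample. If $\Delta=0$, we call $X$ a *Fano variety*. Tian's α-invariant is

$$\alpha(X,\Delta)=\inf\{\operatorname{lct}(X,\Delta;D)\ :\ 0\le D\sim_{\mathbb Q}-(K_X+\Delta)\}.$$

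If a finite group $G$ acts on the pair, $\alpha_G$ is the same infimum over $G$-invariant $D$. For a Fano variety put

$$\alpha_k(X)=\min\{k\operatorname{lct}(X;D)\ :\ D\in|-kK_X|\}\in\mathbb Q\cup\{\infty\},$$

so that $\alpha(X)=\inf_k\alpha_k(X)$. Tian's stabilization problem ([Ti90, Question 1], [Ti12, Conjecture 5.3]) has been studied in two forms.

* **Attainment.** For every Fano variety, $\alpha(X)=\alpha_k(X)$ for some $k$. In particular, $\alpha(X)$ is rational. This is [CS, Conjecture 1.12]; see also [CPS].
* **Stabilization.** For every Fano manifold, $\alpha(X)=\alpha_k(X)$ for all large $k$.

Both hold for smooth del Pezzo surfaces by Cheltsov [Ch], and for toric Fano manifolds (see Jin–Rubinstein [JR]). The strongest general result is due to Birkar [Bi, Theorem 1.7]: attainment holds whenever $\alpha(X)\le1$. The case $\alpha(X)>1$ remained open, as did rationality.

The known counterexamples concern other polarizations. Ahmadinezhad, Cheltsov and Schicho [ACS] showed that $\alpha<\alpha_1$ for general surfaces of degree at least $8$ in $\mathbb P^3$. Jin [Jin] found a polarized surface whose invariants $\alpha_k$ do not stabilize, and left open whether this can happen for a Fano manifold polarized by $-K_X$.

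We show that both forms fail for the anticanonical polarization.

**Theorem A.** *There is a Fano fourfold $Z$ with*
$$\alpha(Z)=\frac{42}{13-\sqrt5}=3.90\ldots$$
*In particular, $\alpha_k(Z)>\alpha(Z)$ for every $k$. The same value occurs in every even dimension $\ge4$, and for a log Fano pair of dimension two.*

**Theorem B.** *Let $C\subset\mathbb P^2$ be a smooth conic, and let $\varphi\colon C\to\mathbb P^1$ be a map of degree $5$ with a totally ramified point. Let $X$ be the blow-up of $\mathbb P^1\times\mathbb P^2$ along the graph of $\varphi$. Then $X$ is a smooth Fano threefold, and*
$$\alpha_k(X)=\frac{12}{25}\quad(k\text{ even}),\qquad \alpha_k(X)=\frac{12k}{25k-1}\quad(k\text{ odd}).$$
*The same sequence occurs for Fano manifolds of every dimension $\ge3$.*

The variety $Z$ is singular. By Birkar's theorem, a smooth example would have an empty anticanonical system, and no such Fano manifold is known. We do not decide attainment for Fano varieties of dimension two or three, or for the invariants $\alpha_G$ of Fano manifolds.

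The proof of Theorem A has two steps. In §3 we build a log del Pezzo pair from the regular pentagram. Its equivariant α-invariant is computed at the centre of the pentagram, where it is governed by the nef cone of an abelian surface. The use of such cones as a source of irrationality goes back to Cutkosky [Cu]. In §4 we remove the boundary without changing the invariant, using a family of del Pezzo surfaces that degenerates along it. Theorem B is proved in §5.

## 2. Tools

For an effective $\mathbb Q$-Cartier divisor $D$ on a klt variety $X$, put $\lambda_p(D)=1/\operatorname{lct}_p(X;D)$. We write $A_{X,\Delta}$ for log discrepancy. We use the following standard facts; see [Ko], [La, Chapter 9], and [Ka] for (d).

**(a)** The function $\lambda_p$ is homogeneous and subadditive. If $p$ is a smooth point, then $\lambda_p(D)\le\operatorname{mult}_pD$.

**(b)** Log canonical thresholds are preserved by crepant finite covers. In particular, $\alpha(X/G)=\alpha_G(X)$ if $G$ acts freely in codimension one.

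**(c)** Let $D\ne R$ be effective, $\mathbb Q$-linearly equivalent divisors on a projective variety. Then $D=\theta R+(1-\theta)D'$, where $0\le\theta<1$ and $D'\sim_{\mathbb Q}D$ is effective and omits some component of $R$. If $D$ and $R$ are $G$-invariant, so is $D'$. (Take $\theta$ maximal with $\theta R\le D$; compare [ACS, Remark 2.2].)

**(d)** *Inversion of adjunction.* Let $T$ be a normal prime Cartier divisor not contained in the effective divisor $D$. Then $(X,T+D)$ is lc, respectively plt, near $T$ if and only if $(T,D|_T)$ is lc, respectively klt.

We also need an equivariant form of a well-known product formula, whose idea goes back to Viehweg.

**Lemma 2.1.** *Let a finite group $G$ act on a log Fano pair $(S,\Delta)$, and trivially on a Fano variety $V$. Then*
$$\alpha_G(S\times V,\Delta\times V)=\min\{\alpha_G(S,\Delta),\alpha(V)\}.$$
*If $S$ and $V$ are Fano manifolds, then also $\alpha_k(S\times V)=\min\{\alpha_k(S),\alpha_k(V)\}$.*

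*Proof.* The inequality $\le$ is clear. Let $c>0$ be smaller than the minimum, and let $D$ be an invariant effective divisor in the anti-log-canonical class. For divisible $m$, write $mD=\operatorname{div}(\sum f_i\otimes g_i)$. Here the $g_i$ are linearly independent sections on $V$, and the $f_i$ are nonzero invariant sections on $S$.

Take a log resolution $\pi\colon S'\to S$ of $\Delta$ and of the linear system spanned by the $f_i$. Let $m\Phi$ be its fixed part, and write $K_{S'}+\Delta'=\pi^*(K_S+\Delta)$. The pullback of $D$ is $\Phi\times V+D'$, where $D'$ is effective and contains no fibre $\{s\}\times V$.

Since $m\Phi\le\pi^*\operatorname{div}f_1$, the snc divisor $\Delta'+c\Phi$ has coefficients at most $1$. Near any $s\in S'$ it is therefore bounded by the sum $\Sigma$ of the coordinate hyperplanes through $s$. The pair $(V,cD'|_{\{s\}\times V})$ is klt. Applying (d) repeatedly, $(S'\times V,\Sigma\times V+cD')$ is lc near this fibre. This proves the first formula. The same argument with $m=k$ proves the second. ∎

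## 3. The pentagram surface

### 3.1. Construction

Take a regular pentagon in $\mathbb R^2\subset\mathbb P^2(\mathbb C)$ with centre $o$. Let $G$ be its symmetry group, of order $10$. We use the following objects.

* The five extended sides $N_i$. They meet in pairs at the five vertices $p_i$ and at the five tips $q_i$ of the pentagram.
* The five axes of symmetry $F_i$. The axis $F_i$ contains $o$, $p_i$ and $q_i$. It meets $N_i$ at the midpoint of that side, and it meets the other four sides at $p_i$ or $q_i$.
* The circle $C_1$ through the $p_i$ and the circle $C_2$ through the $q_i$. They are simply tangent at the circular points $I,J$ on the line at infinity $\ell_\infty$.

The only $G$-orbits of length less than $5$ are $\{o\}$ and $\{I,J\}$. The only invariant line is $\ell_\infty$. No tangent direction at $o$ is invariant.

Let $\widetilde S$ be the blow-up of the ten points $p_i,q_i$. Let $H$ be the class of a line, and let $P$ and $Q$ be the sums of the exceptional curves over the $p_i$ and the $q_i$. Curves keep their names on all birational models. Put $N=\sum N_i$ and $F=\sum F_i$. On $\widetilde S$,

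$$N\sim5H-2P-2Q,\quad F\sim5H-P-Q,\quad C_1\sim2H-P,\quad C_2\sim2H-Q.$$

The $N_i$ are disjoint $(-3)$-curves. Let $\mu\colon\widetilde S\to S$ contract them. Then $S$ is projective, with five singular points of type $\frac13(1,1)$, and $\mu^*K_S=K_{\widetilde S}+\frac13N$.

The curves $C_1,C_2$ avoid the singular points and form a basis of $\operatorname{Pic}(S)^G_{\mathbb Q}$. Write $[a,b]$ for the class of $aC_1+bC_2$. Since $C_1^2=C_2^2=-1$ and $C_1\cdot C_2=4$, we have

$$[a,b]\cdot C_1=4b-a,\qquad[a,b]\cdot C_2=4a-b.$$

Thus the invariant nef cone is spanned by $[1,4]$ and $[4,1]$. It follows that:

* $[a,b]$ is ample if and only if $a<4b$ and $b<4a$;
* an effective class $[a,b]$ has $a,b\ge0$.

Let $\Omega$ be a reduced invariant curve on $S$, with strict transform $\widetilde\Omega\sim dH-mP-nQ$. Put $r=\widetilde\Omega\cdot N_i=d-2m-2n\ge0$. Then $\mu^*\Omega=\widetilde\Omega+\frac r3N$, so

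$$\Omega\sim_{\mathbb Q}\left[m+\tfrac23r,\ n+\tfrac23r\right].\tag{1}$$

If $\Omega$ contains neither $P$ nor $Q$, then $m,n\ge0$. We record the following classes on $S$.

| $-K_S$ | $\ell_\infty$ | $F$ | $P$ | $Q$ |
|---|---|---|---|---|
| $[\frac13,\frac13]$ | $[\frac23,\frac23]$ | $[\frac53,\frac53]$ | $[\frac13,\frac43]$ | $[\frac43,\frac13]$ |

Define
$$B=F+C_2\sim_{\mathbb Q}\left[\tfrac53,\tfrac83\right],\qquad\Delta=\tfrac1{13}B,\qquad L=-(K_S+\Delta)\sim_{\mathbb Q}\tfrac1{39}[8,5].$$

The class $L$ is ample. In smooth local orbifold charts $\Delta$ has multiplicity at most $\frac5{13}$. So $(S,\Delta)$ is a log Fano pair.

**Theorem 3.1.** $\displaystyle\alpha_G(S,\Delta)=\frac{42}{13-\sqrt5}$.

### 3.2. The multiplicity at the centre

**Lemma 3.2.** *The supremum of $\operatorname{mult}_oD$ over all invariant effective $D\sim_{\mathbb Q}L$ is*
$$\tau=\frac{13-\sqrt5}{26}.$$

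*Proof.* Let $Y\to\widetilde S$ be the blow-up of $o$, with exceptional curve $E$. On $Y$ we have $F\sim5H-5E-P-Q$. The curves $N_i\cup F_i$ form five disjoint chains, with $N_i^2=-3$, $F_i^2=-2$ and $N_i\cdot F_i=1$. Moreover,
$$2N+F\sim15H-5(E+P+Q)\sim-5K_Y.$$

Contract the five chains. We obtain a projective surface $W$ with five points of type $\frac15(1,2)$ and with $5K_W\sim0$. Its topological Euler number is $14-10=4$.

Let $\mathcal A\to W$ be the index one cover, of degree $5$. It is étale away from the singular points. Each singular point has index $5$, so it has a single preimage, which is smooth. Hence $\mathcal A$ is a smooth connected projective surface with $K_{\mathcal A}\sim0$. Its Euler number is $5(4-5)+5=0$, so it is an abelian surface. Every pseudoeffective class on $\mathcal A$ is nef, and therefore the same holds on $W$.

Let $\phi=(1+\sqrt5)/2$, and consider the real class
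$$\Pi=\phi\,C_1+\phi^{-1}C_2-\sqrt5\,E$$
on $Y$. Since $\phi+\phi^{-1}=\sqrt5$ and $\phi^2+\phi^{-2}=3$, we get
$$\Pi^2=0,\qquad\Pi\cdot N_i=\Pi\cdot F_i=0,\qquad\Pi\cdot H>0,\qquad\Pi\cdot E=\sqrt5.$$
So $\Pi$ lies in the closure of the positive cone and is pseudoeffective. It is pulled back from $W$, and hence it is nef.

On $Y$ we have $C_1+C_2\sim_{\mathbb Q}\frac15(3F+N)+3E$. Put $\kappa=8-3\phi=5-3\phi^{-1}>0$. Writing $L$ also for its pullback, we find
$$39L\equiv3\Pi+3\sqrt5\,E+\kappa(C_1+C_2).$$
Since $3\sqrt5+3\kappa=39\tau$, this gives
$$L-\tau E\equiv\tfrac1{13}\Pi+\tfrac{\kappa}{195}(3F+N).\tag{2}$$

Intersecting with the nef class $\Pi$ shows that $L-tE$ is not pseudoeffective for $t>\tau$. On the other hand, (2) is pseudoeffective and $L$ is big, so $L-tE$ is big for $0\le t<\tau$. For rational such $t$ there is an effective $D\sim_{\mathbb Q}L$ with $\operatorname{mult}_oD\ge t$. Averaging over $G$ makes $D$ invariant without changing this multiplicity. ∎

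### 3.3. The other points

**Lemma 3.3.** *If $D\sim_{\mathbb Q}L$ is invariant and effective, then $(S,\Delta+4D)$ is lc on $S\setminus\{o\}$.*

*Proof.* The class of $4D$ is $\frac1{39}[32,20]$.

*Step 1: a singular point $p$.* Define the linear function $\Psi([a,b])=\frac a2+b$. We claim that $\lambda_p(\Omega)\le\Psi(\Omega)$ whenever $\Omega$ is the orbit of an irreducible curve.

In the chart $\mathbb C^2\to\mathbb C^2/\mu_3$, the preimage of $\Omega$ has multiplicity $r$. If $\Omega\ne P,Q$, then (1) gives $\Psi(\Omega)=\frac m2+n+r\ge r$, and the claim follows from (a) and (b). The preimages of $P$ and $Q$ are ordinary nodes. So $\lambda_p(P)=\lambda_p(Q)=1$, while $\Psi(P)=\frac32$ and $\Psi(Q)=1$. This proves the claim.

The preimage of $B$ in this chart is smooth. By subadditivity,
$$\lambda_p(\Delta+4D)\le\tfrac1{13}+\Psi(4D)=\tfrac3{39}+\tfrac{36}{39}=1.$$

*Step 2: the points $I$ and $J$.* They do not lie on $F$. It therefore suffices to show that $(S,\Gamma)$ is lc at $I$ for every invariant effective $\Gamma$ of class $\frac1{39}[32,23]$, which is the class of $\frac1{13}C_2+4D$.

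This holds for $\frac{32}{39}C_1+\frac{23}{39}C_2$, because the curves are simply tangent and $\frac{55}{39}<\frac32$. By (c), we may assume that $\Gamma$ omits $C_1$ or $C_2$.

Suppose that $(S,\Gamma)$ is not lc at $I$. By symmetry it is not lc at $J$ either. Write $\Gamma=cC_1+\Omega$, where $\Omega$ omits $C_1$. Then $c\le\frac{32}{39}$. Applying (d) at both points gives
$$2<\Omega\cdot C_1=\tfrac{60}{39}+c.$$
So $c>\frac{18}{39}$, and $\Gamma$ must omit $C_2$. But then
$$\operatorname{mult}_I\Gamma\le c+\tfrac12\,\Omega\cdot C_2=c+\tfrac12\left(\tfrac{105}{39}-4c\right)<\tfrac{69}{78}<1,$$
which contradicts (a).

*Step 3: the remaining points.* These are smooth points whose orbits have length at least $5$. Put
$$\Gamma=\Delta+4D+\tfrac4{39}C_2\sim_{\mathbb Q}\tfrac1{39}[37,32].$$

All coefficients of $\Gamma$ are less than $1$. Otherwise $\Gamma\ge\Omega$ for the orbit $\Omega$ of some irreducible curve, and the class $[a,b]$ of $\Omega$ has $a,b<1$. This excludes $P$ and $Q$. By (1) it forces $m=n=0$ and $d=r=1$, so $\Omega=\ell_\infty$. But the coefficient of $\ell_\infty$ in $\Gamma$ equals its coefficient in $4D$, which is at most $\frac32\cdot\frac{20}{39}<1$.

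Thus the non-klt locus of $(S,\Gamma)$ is finite. On $\widetilde S$ we have $H\sim_{\mathbb Q}\mu^*\ell_\infty-\frac13N$, so
$$H-(K_{\widetilde S}+\mu^*\Gamma)\sim_{\mathbb Q}\mu^*(\ell_\infty-K_S-\Gamma)\sim_{\mathbb Q}\tfrac1{39}\mu^*[2,7].$$
This class is nef and big. Nadel's vanishing theorem [La, Theorem 9.4.8] gives
$$H^1\big(\widetilde S,\mathcal O(H)\otimes\mathcal J(\mu^*\Gamma)\big)=0.$$
Hence the zero scheme of the multiplier ideal has at most $h^0(H)=3$ isolated points. So no orbit of five or more smooth points of $S$ lies in the non-klt locus of $(S,\Gamma)$. As $\Gamma\ge\Delta+4D$, the lemma follows. ∎

*Proof of Theorem 3.1.* Let $\Gamma$ be invariant and effective. We claim that $(S,\Gamma)$ is lc at $o$ if and only if $\operatorname{mult}_o\Gamma\le2$.

Necessity follows by blowing up $o$. Conversely, suppose the multiplicity is at most $2$. Then $E$ has coefficient at most $1$ in the log pullback. The strict transform of $\Gamma$ cuts out an invariant divisor of degree at most $2$ on $E$. Since $G$ has no fixed point on $E$, its coefficients are at most $1$. The claim follows from (d).

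Since $\operatorname{mult}_o\Delta=\frac5{13}$, Lemma 3.2 shows that the infimum of the thresholds at $o$ is
$$\frac{2-5/13}{\tau}=\frac{42}{13-\sqrt5}<4.$$
By Lemma 3.3, all other thresholds are at least $4$. ∎

The map $S\to S/G$ is ramified in codimension one exactly along $F$, with order $2$. Denote images in $S/G$ by bars. By (b), the log Fano pair $(S/G,\frac7{13}\overline F+\frac1{13}\overline C_2)$ has ordinary α-invariant $42/(13-\sqrt5)$. This is the two-dimensional example in Theorem A.

## 4. Removing the boundary

### 4.1. The fibre

Let $(w_0,w_1,w_2,w_3)=(13,35,81,128)$, and consider the surface of degree $256$
$$V=\{g=0\}\subset\mathbb P(w_0,\dots,w_3),\qquad g=x_3^2+x_1^5x_2+x_0x_2^3+x_0^{17}x_1.$$
It is quasi-smooth, and the weights are pairwise coprime. So $V$ has quotient singularities, $-K_V=\mathcal O_V(1)$, and $K_V^2=2/(13\cdot35\cdot81)$.

This surface occurs in the list of Johnson and Kollár [JK], and its α-invariant was computed in [CPS]. We need only the following bound.

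**Lemma 4.1.** $\alpha(V)\ge13/2$.

*Proof.* Let $p\in V$ have orbifold order $r$. Choose a curve $\Gamma\in|\mathcal O_V(d)|$ through $p$ as follows.

* If $x_0(p)=0$, take $\{x_0=0\}$. Here $d=13$ and $r\le81$.
* If $x_0(p)\ne0$ and $x_1(p)=0$, take $\{x_1=0\}$. Here $d=35$ and $r\le13$.
* Otherwise take $\{x_1^{13}=\beta x_0^{35}\}$ for a suitable $\beta\ne0$. Here $d=455$ and $r=1$.

Each of these curves is reduced and irreducible. In the last case, its preimage in the chart $x_0=1$ consists of the thirteen disjoint irreducible curves $x_1=c$, $x_3^2+x_2^3+c^5x_2+c=0$ with $c^{13}=\beta$, and $\mu_{13}$ permutes them transitively. In all cases the term $x_3^2$ shows that $\Gamma$ has multiplicity at most $2$ in the orbifold chart at $p$.

Thus $\frac1d\Gamma$ has orbifold multiplicity at most $\frac2{13}$. An effective $D\sim_{\mathbb Q}-K_V$ omitting $\Gamma$ has orbifold multiplicity at most $rD\cdot\Gamma=rdK_V^2\le\frac2{35}$. The lemma follows from (a), (b) and (c). ∎

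### 4.2. The fourfold

Put $(n_0,n_1,n_2,n_3)=(1,3,7,11)$ and $\theta_i=n_i/w_i$. We will use that

$$\sum n_i=22,\qquad\tfrac1{13}=\theta_0\le\theta_i<\tfrac19.\tag{3}$$

For a monomial $\mathbf m=\prod x_i^{a_i}$, let $n(\mathbf m)=\sum n_ia_i$. The four monomials of $g$ have $n=22,22,22,20$.

The graded ring $\mathbb C[x_0,\dots,x_3]/(g)$ has as a basis the monomials with $a_3\le1$. Summing over this basis, define
$$\mathcal R=\bigoplus_{\mathbf m}\mathcal O_S\big(-n(\mathbf m)B\big)\,\mathbf m\ \subset\ \mathcal O_S\otimes\mathbb C[x_0,\dots,x_3]/(g).$$
This is a graded subalgebra, because eliminating $x_3^2$ does not increase $n$. Let
$$f\colon\mathcal X=\operatorname{Proj}_S\mathcal R\to S.$$
The group $G$ acts on $\mathcal X$ through its action on $S$, fixing the $x_i$. Over $S\setminus B$, the variety $\mathcal X$ coincides with $M:=S\times V$.

Let $U\subset S$ be a smooth open set on which $B=\{s=0\}$. Over $U$, the algebra $\mathcal R$ is generated by $y_i=s^{n_i}x_i$, and $\mathcal X$ is the hypersurface

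$$y_3^2+y_1^5y_2+y_0y_2^3+s^2y_0^{17}y_1=0\quad\text{in }U\times\mathbb P(13,35,81,128).\tag{4}$$

Its fibres are integral surfaces. Its affine cone is a hypersurface that is smooth in codimension one, so it is normal.

Near a singular point of $S$, write $U=\widehat U/\mu_3$ with $\widehat U$ smooth. Choose an eigenfunction $s$ defining the preimage of $B$. Then $\mathcal R|_U$ is the algebra of invariants of the corresponding algebra on $\widehat U$. So $f^{-1}(U)$ is the quotient of (4) by an action of $\mu_3$, which is free outside one fibre.

Hence $\mathcal X$ is a normal projective fourfold, and all fibres of $f$ have dimension two.

Let $\Theta_i=\{y_i=0\}\subset\mathcal X$ and $\Theta_i'=\{x_i=0\}\subset M$. The $\Theta_i$ are $G$-invariant, $\mathbb Q$-Cartier and $f$-ample, and they have no common point. The rational function $h_i=x_0^{w_i}/x_i^{13}$ satisfies

$$\frac{\operatorname{div}_{\mathcal X}h_i}{13w_i}=\frac{\Theta_0}{13}-\frac{\Theta_i}{w_i}+(\theta_i-\theta_0)f^*B,\qquad\frac{\operatorname{div}_Mh_i}{13w_i}=\frac{\Theta_0'}{13}-\frac{\Theta_i'}{w_i}.\tag{5}$$

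Put $\Delta_M=\Delta\times V$.

**Lemma 4.2.** *With canonical $\mathbb Q$-divisors defined by one and the same rational pluricanonical form,*
$$K_{\mathcal X}+\tfrac1{13}\Theta_0=f^*(K_S+\Delta),\qquad K_M+\Delta_M+\tfrac1{13}\Theta_0'=\operatorname{pr}_S^*(K_S+\Delta).\tag{6}$$
*Moreover, $-K_{\mathcal X}$ is ample.*

*Proof.* Let $\xi$ be the weighted Euler vector field. The Poincaré residue
$$\omega=\operatorname{Res}\frac{\iota_\xi(dx_0\wedge\dots\wedge dx_3)}{g}$$
generates $\omega_V(1)$. So $\eta=\omega^{13}/x_0$ is a rational $13$-canonical form on $V$ with divisor $-\{x_0=0\}$.

Now form the analogous relative residue for (4). The substitution $y_i=s^{n_i}x_i$ multiplies both the relative volume form and the equation by $s^{22}$. So this residue is again $\omega$. It generates $\omega_{\mathcal X/U}(1)$ in codimension one, since each fibre meets the singular locus of the weighted projective space in finitely many points.

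Since $\eta=s\,\omega^{13}/y_0$, its divisor as a relative form on $\mathcal X$ is $f^*B-\Theta_0$. Multiplying $\eta$ by the thirteenth power of a rational $2$-form on $S$ gives (6). The fibres over the singular points of $S$ have codimension two and do not affect this computation.

By (5) and (6), for each $i$ we have
$$-K_{\mathcal X}\sim_{\mathbb Q}f^*(-K_S-\theta_iB)+\tfrac1{w_i}\Theta_i.$$
The divisor $-K_S-\theta B$ has class $\frac13[1-5\theta,1-8\theta]$, which is ample for $0\le\theta<\frac19$. Every curve in $\mathcal X$ lies outside some $\Theta_i$. So by (3), $-K_{\mathcal X}-\varepsilon f^*L$ is nef for small $\varepsilon>0$. It is also $f$-ample. Hence $-K_{\mathcal X}$ is ample. ∎

**Proposition 4.3.** *The variety $\mathcal X$ is klt, and $\alpha_G(\mathcal X)=\alpha_G(S,\Delta)$.*

*Proof.* Put $\alpha_0=\alpha_G(S,\Delta)$, so that $1<\alpha_0<4$. By Lemmas 2.1 and 4.1, $\alpha_G(M,\Delta_M)=\alpha_0$.

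Take an equivariant common resolution $p\colon\mathcal W\to M$, $q\colon\mathcal W\to\mathcal X$. By (6),
$$R:=q^*K_{\mathcal X}-p^*(K_M+\Delta_M)=\tfrac1{13}\big(p^*\Theta_0'-q^*\Theta_0\big).$$

We claim that $R\ge0$. Let $v$ be a divisorial valuation, and put $\rho_i=v(h_i)/(13w_i)$. We have $\min_iv(\Theta_i)=\min_iv(\Theta_i')=0$. So (5) and (3) give

$$\frac{v(\Theta_0)}{13}=\max_i\big(\rho_i-(\theta_i-\theta_0)\,v(f^*B)\big)\le\max_i\rho_i=\frac{v(\Theta_0')}{13}.\tag{7}$$

This proves the claim.

Let $D\sim_{\mathbb Q}-K_{\mathcal X}$ be invariant and effective. The effective divisor $q^*D+R$ is $\mathbb Q$-linearly equivalent to $-p^*(K_M+\Delta_M)$. It therefore equals $p^*D_M$ for an invariant effective divisor $D_M\sim_{\mathbb Q}-(K_M+\Delta_M)$. For every $v$ and $c$,

$$A_{\mathcal X}(v)-c\,v(D)=A_{M,\Delta_M}(v)-c\,v(D_M)+(c-1)\,v(R).\tag{8}$$

For $c=1$ the right side is positive, so $\mathcal X$ is klt. For $c=\alpha_0$ it is nonnegative, so $\alpha_G(\mathcal X)\ge\alpha_0$.

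For the opposite inequality, take $v=\operatorname{ord}_{E\times V}$, where $E$ is the exceptional curve over $o$. Then $v(\Theta_0')=0$, and (7) gives $v(\Theta_0)=v(R)=0$. Hence $A_{\mathcal X}(v)=A_{S,\Delta}(E)=\frac{21}{13}$.

If $D_S\sim_{\mathbb Q}L$ is invariant and effective, so is $D=f^*D_S+\frac1{13}\Theta_0\sim_{\mathbb Q}-K_{\mathcal X}$. We have $v(D)=\operatorname{mult}_oD_S$. By Lemma 3.2, $\alpha_G(\mathcal X)\le21/(13\tau)=\alpha_0$. ∎

### 4.3. Proof of Theorem A

We check that $G$ acts freely in codimension one on $\mathcal X$. Suppose that a nontrivial element fixes a prime divisor pointwise. The image of this divisor in $S$ is a pointwise fixed curve. So the element is a reflection, and the divisor is the preimage of its axis $F_i$.

Near a general point of $F_i$, choose $s$ so that the reflection sends $s$ to $-s$. All the $n_j$ are odd, so it changes the sign of every $y_j$. Since $w_0,w_1,w_2$ are odd and $w_3$ is even, it acts on the fibre by
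$$[y_0:y_1:y_2:y_3]\mapsto[y_0:y_1:y_2:-y_3].$$
This is not the identity on $\{y_3^2+y_1^5y_2+y_0y_2^3=0\}$, a contradiction.

Therefore $Z=\mathcal X/G$ is a Fano fourfold. By (b), Proposition 4.3 and Theorem 3.1,
$$\alpha(Z)=\alpha_G(\mathcal X)=\frac{42}{13-\sqrt5}.$$
By Lemmas 2.1 and 4.1, the products $Z\times V^j$ have the same α-invariant. The two-dimensional pair was constructed at the end of §3. ∎

## 5. Proof of Theorem B

The notation in this section is independent of §§3–4.

Let $\overline\Sigma=\mathbb P^1\times C$, and let $\Gamma\subset\overline\Sigma$ be the graph of $\varphi$. It has bidegree $(1,5)$. Let $\pi\colon X\to\mathbb P^1\times\mathbb P^2$ be its blow-up, with exceptional divisor $E$. Let $\Sigma\cong\overline\Sigma$ be the strict transform of $\overline\Sigma$. Write $U$ for a fibre of $X\to\mathbb P^1$, and $H$ for the pullback of a line. Then
$$\Sigma\sim2H-E,\qquad-K_X\sim2U+H+\Sigma.$$

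The restriction $-K_X|_\Sigma$ has bidegree $(1,1)$. It follows that $-K_X$ is big and positive on every curve, so it is ample by the base point free theorem. (The threefold belongs to family 3-5 of Mori and Mukai.)

For each fibre $U$, put
$$D_U=2U+\tfrac32\Sigma+\tfrac12E\sim_{\mathbb Q}-K_X.$$

Let $D\sim_{\mathbb Q}-K_X$ be effective. Let $\sigma$ and $e$ be its coefficients along $\Sigma$ and $E$, and write $\pi_*D=\sigma\overline\Sigma+\Omega$. Since $D=\pi^*\pi_*D-E$, the divisor $\Omega$ has bidegree $(2,3-2\sigma)$ and
$$\operatorname{mult}_\Gamma\Omega=1+e-\sigma\ge0.$$
In a general fibre $\mathbb P^2$, intersect $\Omega$ with a general conic through four of the five points of $\Gamma$. This gives $2(3-2\sigma)\ge4(1+e-\sigma)$, that is,

$$e\le\tfrac12.\tag{9}$$

**Lemma 5.1.** *Let $p\in U$. If $D$ omits one of $U$, $\Sigma$, $E$, then $\lambda_p(D)\le2$.*

*Proof.* First suppose that $\pi(p)\notin\overline\Sigma$. A general fibre $U'$ is a smooth del Pezzo surface of degree $4$, so $\alpha(U')=\frac23$ by [Ch]. For $0<c<\frac12$, the pair $(X,U'+cD)$ is therefore plt near $U'$.

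The divisor $-(K_X+U'+cD)$ has degree $1-2c>0$ on the fibres of the $\mathbb P^1$-bundle $X\to\mathbb P^2$ over $\mathbb P^2\setminus C$. By the Kollár–Shokurov connectedness theorem [Ko], the non-klt locus meets each such fibre in a connected set. This set contains the point on $U'$ as an isolated point, so it does not contain $p$. Hence $\lambda_p(D)\le2$.

Now suppose that $\pi(p)\in\overline\Sigma$. Let $T$ be a surface germ at $\pi(p)$ containing the germ of $\Gamma$; it may be empty if $\pi(p)\notin\Gamma$. Near $p$ we have
$$K_X+\tfrac12D\le\pi^*\Big(K_{\mathbb P^1\times\mathbb P^2}+\tfrac12(\sigma\overline\Sigma+T+\Omega)\Big).$$
It suffices to choose $T$ so that the pair on the right is lc at $\pi(p)$.

*Case $\sigma\le1$.* Take $T=\overline\Sigma$. Then $\overline\Sigma$ has coefficient at most $1$. We can write
$$\Omega|_{\overline\Sigma}=(1-\sigma)\Gamma+\Omega',$$
where $\Omega'$ is effective of bidegree $(1+\sigma,1+\sigma)$. The curve $\Gamma$ is smooth and $\alpha(\mathbb P^1\times\mathbb P^1)=\frac12$. So
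$$\lambda_{\pi(p)}(\Omega|_{\overline\Sigma})\le(1-\sigma)+(1+\sigma)=2,$$
and we conclude by (d).

*Case $\sigma>1$.* Then $e\ge\sigma-1>0$, so $D$ omits $U$. Restricting to the plane $\pi(U)$ gives $\operatorname{mult}_{\pi(p)}\Omega\le3-2\sigma$. Take $T$ smooth and transversal to $\overline\Sigma$. By (a),
$$\lambda_{\pi(p)}(\sigma\overline\Sigma+T+\Omega)\le\sigma+(3-2\sigma)<2.\qquad∎$$

**Lemma 5.2.** *For every fibre $U$ and every $p\in U$, we have $\lambda_p(D_U)\le\frac{25}{12}$.*

*Proof.* Away from $E$, the divisor $U+\Sigma$ is snc and the claim is clear. Near a point of $\Gamma\cap\pi(U)$, choose analytic coordinates $(u,y,z)$ with
$$\pi(U)=\{u=0\},\qquad\overline\Sigma=\{z=0\},\qquad\Gamma=\{z=u-y^r=0\}.$$
Here $r\le5$ is the ramification index of $\varphi$. The blow-up has two charts.

1. Coordinates $(y,z,w)$, with $U=\{y^r+zw=0\}$ and $E=\{z=0\}$. This chart misses $\Sigma$.
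2. Coordinates $(y,t,s)$, where $z=ts$, with $U=\{y^r+t=0\}$, $E=\{t=0\}$ and $\Sigma=\{s=0\}$.

In each chart, $U$ and $E$ are normal toric surfaces. Each cuts out on the other $r$ times a toric boundary curve. In the second chart, $\Sigma$ cuts out the other boundary curve. By (d), both $(X,U+\frac15E+\Sigma)$ and $(X,\frac15U+E+\Sigma)$ are lc. The lemma follows, because
$$\tfrac{12}{25}D_U\le\tfrac{19}{20}\left(U+\tfrac15E+\Sigma\right)+\tfrac1{20}\left(\tfrac15U+E+\Sigma\right).\qquad∎$$

*Lower bound for $\alpha_k$.* Let $kD\in|-kK_X|$. Fix a point $p$, and let $U$ be the fibre through it. By (c), write $D=\theta D_U+(1-\theta)D'$ with $D'$ as in Lemma 5.1, allowing $\theta=1$ if $D=D_U$. The two lemmas give
$$\lambda_p(D)\le\tfrac{25}{12}\theta+2(1-\theta)=2+\tfrac\theta{12}.$$
Hence $\alpha_k(X)\ge\frac{12}{25}$ for all $k$.

Suppose that $k$ is odd. Since $ke$ is an integer, (9) gives $\theta\le2e\le\frac{k-1}k$. Thus $\alpha_k(X)\ge\frac{12k}{25k-1}$.

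*Upper bound for $\alpha_k$.* Take a totally ramified point, so that $r=5$, and let $U$ be the corresponding fibre. In the second chart, let $v$ be the monomial valuation with weights $(1,5,0)$ on $(y,t,s)$. Then
$$A_X(v)=6,\qquad v(U)=v(E)=5,\qquad v(\Sigma)=0,\qquad v(D_U)=\tfrac{25}2.$$
For even $k$, the divisor $kD_U\in|-kK_X|$ gives $\alpha_k(X)\le\frac{12}{25}$.

Let $H_0$ be the pullback of the tangent line to $C$ at the ramification point. Then $v(H_0)=2$. So $D_1=2U+\Sigma+H_0\in|-K_X|$ has $v(D_1)=12$. For odd $k$, the divisor $(k-1)D_U+D_1\in|-kK_X|$ has value $(25k-1)/2$. This gives $\alpha_k(X)\le\frac{12k}{25k-1}$.

Finally, $\alpha_k(\mathbb P^1)=\frac12\ge\alpha_k(X)$. By Lemma 2.1, the products $X\times(\mathbb P^1)^j$ have the same invariants $\alpha_k$ as $X$. ∎
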